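\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}[prop]{Definition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thm_main}{Main Theorem}
\newtheorem*{thm_1}{Theorem}
\newtheorem*{cor_1}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hyp}{\mathrm{hyp}}

\begin{document}
\title{Concordance rigidity of hyperbolic fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K10}

\begin{abstract}
We prove that two hyperbolic fibered knots with irreducible Alexander polynomials are topologically concordant only if they are isotopic. More generally, a connected sum of such knots is topologically slice only if its summands cancel in pairs. This was previously known under the assumption that the slice disk is homotopy ribbon. The proof gives a restriction on every fibered knot which is slice in a rational homology ball: after compressing the monodromy, the hyperbolic pieces of its mapping torus are paired by a free orientation-reversing involution. As applications, we show that every satellite operator of non-zero winding number is injective on a large class of hyperbolic fibered knots, and we prove a partial converse to Kawauchi's construction of rationally slice knots.
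\end{abstract}

\maketitle

\section{Introduction}

An oriented knot in $\mathbb{S}^3$ is (topologically) \textit{slice} if it bounds a locally flat disk in $\mathbb{B}^4$. Knots $K$ and $J$ are \textit{concordant} if $K\#-J$ is slice, where $-J$ is the mirror image of $J$ with its orientation reversed. Given a subring $R\subseteq\Q$, one may replace $\mathbb{B}^4$ by any $R$-homology ball with boundary $\mathbb{S}^3$. This gives the notions of \textit{$R$-slice} and \textit{$R$-concordant} knots.

Ray \cite{Ray} showed that if a smoothly slice knot bounds a punctured Klein bottle with zero framing, then the surgery curve on that surface is $\Z[\frac12]$-slice. She deduced that knots with smoothly concordant $(2,p)$--cables are $\Z[\frac12]$-concordant. With Cochran and Davis she extended this to all satellite operators of non-zero winding number \cite{CDR}. These results lead to a basic question: how much of a knot is remembered by its concordance class, or by its $\Q$-concordance class?

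For fibered knots the slice-ribbon conjecture predicts an answer. Casson and Gordon \cite{CG83} proved that the closed monodromy of a homotopy ribbon fibered knot extends over a handlebody. Miyazaki \cite{Miy} deduced that a homotopy ribbon sum of fibered knots with irreducible Alexander polynomials must cancel in pairs. This circle of ideas has been developed further in \cite{Baker,AR}, and it has been a source of proposed counterexamples to the slice-ribbon conjecture \cite{AT}. It requires the knot group to surject onto the group of the disk complement. Obstructions which apply to arbitrary disks, such as those of \cite{CG86,COT} or those from gauge theory, have confirmed such predictions for particular knots and families; see for example \cite{CKL,DKMPS,KPT}.

We remove the ribbon hypothesis for hyperbolic knots. Call a fibered knot with fiber $F$ \textit{anisotropic} if $H_1(F;\Q)$ has no non-zero subspace which is both invariant under the monodromy and isotropic for the intersection form. This holds if the Alexander polynomial has no non-constant factor $f(t)f(t^{-1})$, and in particular if it is irreducible.

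\begin{thm_main}
Let $K_1,\dots,K_n$ be hyperbolic fibered knots. Suppose that either
\begin{enumerate}
\item[a.] each $K_i$ is anisotropic and $K_1\#\cdots\#K_n$ is topologically slice, or
\item[b.] each $\Delta_{K_i}$ is irreducible with a root on the unit circle, and $K_1\#\cdots\#K_n$ is topologically $\Q$-slice.
\end{enumerate}
Then the indices can be partitioned into pairs $\{i,j\}$ with $K_j$ isotopic to $-K_i$. In particular, the sum is ribbon.
\end{thm_main}

Thus anisotropic hyperbolic fibered knots are concordant if and only if they are isotopic. Such a knot is concordant to its reverse only if it is reversible, and it has finite concordance order only if it is negative amphichiral. As far as we know, these statements are new in the smooth category as well. The same argument gives a restriction with no hypothesis on the Alexander polynomial (Theorem \ref{general}).

\begin{thm_1}
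Let $K$ be a $\Q$-slice fibered knot. Then its closed monodromy extends over a compression body, possibly trivial, such that the hyperbolic part of the mapping torus of the inner boundary has a free orientation-reversing involution.
\end{thm_1}

We obtain no information about the Seifert fibered pieces, so we do not prove that every fibered slice knot is homotopy ribbon. Combining the Main Theorem with \cite{Ray,CDR} gives the following (Corollary \ref{sat}).

\begin{cor_1}
Let $K$ and $J$ be hyperbolic fibered knots with irreducible Alexander polynomials and non-zero signatures. Let $P$ be a pattern of non-zero winding number, such as a cable. If $P(K)$ and $P(J)$ are smoothly concordant, then $K$ and $J$ are isotopic.
\end{cor_1}

Here is an outline of the proof. In Section 2 we show that a slice disk gives a monodromy-invariant Lagrangian $L$ in the homology of the fiber, with coefficients in the skew field of a residually nilpotent group. A cycle in $L$ then has zero intersection with all of its iterates under the monodromy. On a pseudo-Anosov piece the $n$th iterate produces about $\lambda^n$ crossings. We show that these can cancel only if two different lifts of pseudo-Anosov pieces have the same stabilizer. The main difficulty is that cycles in $L$ have infinite support. Sections 3 and 4 provide the algebra and the estimates needed to handle this, and Section 5 completes the argument.

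Several ideas come from earlier work. The use of planar covers in Lemma \ref{loop} is from \cite{CG83}. Intersecting a curve with its high iterates is an idea of Casson and Long \cite{CL}. Our conclusion is modeled on Bonahon's theory of cobordism of surface automorphisms \cite{Bon}. The induction in Section 3 is a version of that of Hughes \cite{Hug,DHS}. Skew fields and von Neumann algebras were introduced into knot concordance in \cite{COT}.

\subsection{Notation and definitions}
We write $M_K$ for the zero-framed surgery on $K$. For a countable group $G$, let $\N(G)$ be its von Neumann algebra, with trace $\tr$ and norms $\|\cdot\|_p$. Let $\U(G)\supseteq\ell^2(G)$ be the algebra of affiliated operators, and let $\D(G)$ be the division closure of $\Q G$ in $\U(G)$; see \cite[Chapters 8 and 10]{Luck}. Elements of $\N(G)$ are called \textit{bounded}. Any finite subset of $\U(G)$ can be made bounded by multiplying it, on a chosen side, by a bounded element which is invertible in $\U(G)$.

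Suppose that $G$ is residually torsion-free nilpotent, and let $G_j$ be its rational lower central series. The groups $G/G_j$ are torsion-free nilpotent, $\bigcap G_j=1$, and every non-trivial finitely generated subgroup of $G$ surjects onto $\Z$. We use the following facts.
\begin{itemize}
\item $\D(G)$ is a skew field \cite{JL}.
\item The rank over $\D(G)$ of a matrix over $\Z G$ is the limit of the ranks of its images over $\D(G/G_j)$ \cite{Sch}.
\item If $G/G'$ is torsion-free nilpotent, then $\U(G')$ and $G$ generate a crossed product $\U(G')*(G/G')$, and $\D(G)$ is the Ore field of fractions of $\D(G')*(G/G')$ \cite[Chapter 10]{Luck}.
\end{itemize}

Let $\widehat\Sigma$ be a $G$-cover of a compact oriented surface $\Sigma$. For a ring $R\supseteq\Z G$ we write $H_*(\Sigma;R)$ for the homology of $R\otimes_{\Z G}C_*(\widehat\Sigma)$. The intersection form is
$$\langle z,z'\rangle=\sum_{g\in G}(z\cdot gz')\,g,$$
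extended by $\langle az,bz'\rangle=a\langle z,z'\rangle b^*$. Square-summable cycles in $\widehat\Sigma$ define classes in $H_1(\Sigma;\U(G))$, and for these $\tr\langle z,z'\rangle$ is the ordinary intersection number $z\cdot z'$. The letter $C$ denotes constants which may change from line to line.

\section{Properties of fibered knots bounding slice disks}

Let $\Gamma$ be a countable group with a surjection $\eps:\Gamma\to\Z$ whose kernel $G$ is residually torsion-free nilpotent, and put $\D=\D(G)$. Let $\varphi$ be an orientation-preserving homeomorphism of a closed oriented surface $\Sigma$, possibly disconnected, and let $M$ be its mapping torus. Consider a map $M\to B\Gamma$ which pulls $\eps$ back to the class of the fibration.

This map induces a $G$-cover $\widehat\Sigma\to\Sigma$. The group $\Gamma$ acts on $\widehat\Sigma$, with $\gamma$ covering $\varphi^{\eps(\gamma)}$. Hence $\Gamma$ acts on $H_1(\Sigma;\D)$ by $\gamma(a\otimes z)=\gamma a\gamma^{-1}\otimes\gamma z$, and it preserves
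$$L=\ker\big(H_1(\Sigma;\D)\to H_1(G;\D)\big).$$

\begin{defn}
The map $M\to B\Gamma$ is \textit{Lagrangian} if $L$ equals its annihilator under the intersection form.
\end{defn}

Now let $K$ be a fibered knot bounding a locally flat disk in a $\Q$-homology ball, and let $W$ be the exterior of the disk. Then $\partial W=M_K$, and $W$ is a $\Q$-homology circle. The map $\eps:\pi_1(W)\to H_1(W)/\text{torsion}=\Z$ sends the meridian to an integer $c\geq1$. If the disk lies in $\mathbb{B}^4$, then $c=1$.

Let $N=\ker\eps$, and let $\widetilde W$ be the corresponding cover, with deck transformation $t$. The space $H_*(\widetilde W;\Q)$ is finite-dimensional, and $t-1$ is invertible on $H_2(\widetilde W;\Q)$ \cite{Mil}. Let $N_\infty$ be the intersection of the rational lower central series of $N$, and put
$$\Gamma=\pi_1(W)/N_\infty,\qquad G=N/N_\infty .$$
We obtain a map $M_K\to B\Gamma$ as above. Here $\Sigma$ consists of $c$ copies of the closed fiber, and $\varphi^c$ is the closed monodromy on each copy.

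\begin{prop}\label{lagr}
The map $M_K\to B\Gamma$ is Lagrangian. Moreover, the kernel of $H_1(\Sigma;\Q)\to H_1(\widetilde W;\Q)$ is isotropic.
\end{prop}

\begin{proof}
In the Wang sequence, $[W]$ maps to a class $\eta\in H_3(\widetilde W,\partial\widetilde W;\Z)$ with boundary $\pm[\Sigma]$. So $[\Sigma]=0$ in $H_2(G;\Z)$, and $\Sigma$ bounds a compact oriented $3$-manifold $Y$ over $BG$. By Poincar\'e--Lefschetz duality, the kernel of $H_1(\Sigma;\D)\to H_1(Y;\D)$ equals its annihilator. This kernel lies in $L$, so it suffices to prove that $\dim L\leq\frac12\dim H_1(\Sigma;\D)$.

By Milnor duality \cite{Mil}, which holds for any finite Poincar\'e pair, cap product with $\eta$ gives isomorphisms
$$H^i(\widetilde W;R)\longrightarrow H_{3-i}(\widetilde W,\partial\widetilde W;R)$$
for $R=\Q$. By the five lemma it does so for every finite-dimensional unipotent $\Q N$-module $R$.

Fix $j$, put $A=G/G_j$, and take $R=\Q A/I^k$, where $I$ is the augmentation ideal. Suppose that $z\in H_1(\Sigma;R)$ dies in $H_1(\widetilde W;R)$. Then $z=\partial(u\cap\eta)$ for some $u\in H^1(\widetilde W;R)$, and pairing with $z$ is, up to sign, evaluation of $u$. So the kernel of $H_1(\Sigma;R)\to H_1(\widetilde W;R)$ is isotropic. The case $k=1$ is the second assertion.

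A $1$-cocycle on $N$ with values in a unipotent module defines a homomorphism to a group of unipotent affine maps, so it vanishes on $N_\infty$. Applying this to the dual of $R$ gives $H_1(\widetilde W;R)=H_1(G;R)$. Since $\bigcap_kI^k=0$ \cite[Chapter VI]{Pas}, the kernel of $H_1(\Sigma;\Q A)\to H_1(G;\Q A)$ is isotropic. The same then holds over the Ore field $\D(A)$.

Choose a finite complex $X\supseteq\Sigma$ over $BG$ such that $L$ is the kernel of $H_1(\Sigma;\D)\to H_1(X;\D)$. Over each $\D(G/G_j)$ the corresponding kernel is isotropic, so it has at most half the dimension. All these dimensions are determined by the ranks of finitely many matrices over $\Z G$. Letting $j\to\infty$ completes the proof.
\end{proof}

\begin{lem}\label{loop}
Let $F\subseteq\Sigma$ be a compact connected subsurface. The kernel of $\pi_1(F)\to G$ is normally generated by finitely many disjoint simple closed curves.
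\end{lem}

\begin{proof}
Closed curves in $\widehat\Sigma$ represent elements of $L$, since $H_1(G;\Z G)=0$. So any two of them have intersection number zero, and the regular cover of $F$ given by the kernel is planar. By Maskit's planarity theorem \cite{Mas}, the kernel is normally generated by powers of finitely many disjoint simple closed curves. As $G$ is torsion-free, it contains the curves themselves.
\end{proof}

We call a connected subsurface \textit{injective} if its fundamental group injects into $G$.

\begin{prop}\label{inj}
Let $F\subseteq\Sigma$ be a $\varphi$-invariant subsurface whose components each have one boundary circle. If $H_1(F;\Q)$ has no non-zero invariant isotropic subspace, then every component of $F$ is injective.
\end{prop}

\begin{proof}
Put $V=H_1(\widetilde W;\Q)$. By Proposition \ref{lagr} and the hypothesis, $H_1(F;\Q)$ injects into $V$. So the curves given by Lemma \ref{loop} are null-homologous in $F$, and they separate. Attaching disks along them shows that the image in $G$ of the group of each component is a free product of a free group and groups of closed surfaces $F_l$ of positive genus. If some component is not injective, then there is at least one $F_l$.

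By the Kurosh theorem, $\varphi$ permutes the conjugacy classes of these closed surface groups. Hence $U=\bigoplus_lH_1(F_l;\Q)$ is an invariant symplectic subspace of $H_1(F;\Q)$. Given a symplectic basis $\{a_i,b_i\}$ of $U$, the element $w=\sum a_i\wedge b_i\in\bigwedge^2V$ is non-zero and fixed by $t$.

The surface relations of the $F_l$ hold in $G$, so $w$ lies in the kernel of the commutator map
$$\textstyle\bigwedge^2V\longrightarrow\big([N,N]/[N,[N,N]]\big)\otimes\Q .$$
By the five-term exact sequence \cite{Sta}, this kernel is the image of $H_2(\widetilde W;\Q)$. But $t-1$ is invertible on that image, a contradiction.
\end{proof}

\section{Linear relations over a subgroup}

The following result will let us pass from a cycle defined over a large group to cycles defined over finitely generated subgroups of a surface group.

\begin{prop}\label{disjoint}
Let $G$ be countable and residually torsion-free nilpotent, and let $H\leq G$. If $a_1,\dots,a_m\in\D(G)$ are right linearly independent over $\D(H)$, then they are right linearly independent over $\U(H)$.
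\end{prop}

We first set up an induction. Define terms and denominators recursively. A \textit{term} is a formal product
$$\tau=q\,s_1^{-1}\cdots s_r^{-1}\,g,$$
where $q\in\Q$, $r\geq0$, $g\in G$, and the $s_i$ are denominators. We call $g$ the \textit{final letter} of $\tau$. The group elements occurring in the $s_i$, at any depth, are its \textit{inner letters}. A \textit{denominator} is a finite formal sum of terms which has non-zero value in $\D(G)$ and in which some term has final letter $1$.

Give terms and formal sums the ordinal \textit{weights}
$$|\tau|=\omega^{|s_1|}\oplus\cdots\oplus\omega^{|s_r|},\qquad |\tau_1+\cdots+\tau_k|=\omega^{|\tau_1|}\oplus\cdots\oplus\omega^{|\tau_k|},$$
where $\oplus$ is the natural sum. Group elements can be moved to the right by conjugating letters, which does not change weights. So a product of terms is a term whose weight is the natural sum of their weights. Likewise, the inverse of a formal sum $s$ with non-zero value is a term of weight $\omega^{|s|}$. It follows that every element of $\D(G)$ is a sum of terms.

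Let $B\leq G$, and let $\theta:B\to\Z$ be a surjection with kernel $B_0$ and with $\theta(t)=1$. Then $\D(B)$ embeds in the skew Laurent series field $\D(B_0)((t))$, so its elements have homogeneous components.

\begin{lem}\label{weight}
Let $\tau$ be a term with all its letters in $B$. If $\theta$ kills the inner letters of $\tau$, then $\tau$ is homogeneous. Otherwise, each homogeneous component of $\tau$ is a sum of terms of weight less than $|\tau|$.
\end{lem}

\begin{proof}
The first assertion is clear. For the second we induct on the depth of $\tau$. Let $s$ be a denominator of $\tau$ containing a letter not killed by $\theta$. We claim that each component $s_d$ of $s$ is a formal sum with $|s_d|<|s|$.

If some term of $s$ has an inner letter not killed by $\theta$, then by induction each such term is replaced in $s_d$ by terms of smaller weight. The other terms are kept or omitted, so the claim holds. Otherwise the terms of $s$ are homogeneous, one of degree zero and another of non-zero degree. Then $s_d$ omits a term, and the claim holds again.

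Let $s_{d_0}$ be the lowest non-zero component. By the geometric series, each component of $s^{-1}$ is a finite sum of products of copies of $s_{d_0}^{-1}$ and terms of the various $s_d$. Each factor has weight less than $\omega^{|s|}$, and hence so does each product. Multiplying the expansions of the factors of $\tau$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{disjoint}]
Call a right submodule of $\U(H)^m$ \textit{rational} if it is spanned by vectors in $\D(H)^m$. Equivalently, it is the kernel of a matrix over the skew field $\D(H)$. Arbitrary intersections of rational submodules are rational, as are their preimages under matrices over $\D(H)$. So it suffices to prove that
$$\mathcal{R}=\Big\{u\in\U(H)^m:\ \sum\tau_iu_i=0\Big\}$$
is rational for all terms $\tau_1,\dots,\tau_m$ and all subgroups $H$. We induct on $|\tau_1+\cdots+\tau_m|$. Equality of two such kernels may be checked on bounded vectors.

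Let $B$ be the subgroup generated by all the inner letters. Write $\tau_i=\sigma_ig_i$, where $\sigma_i\in\D(B)$ and $g_i$ is the final letter. Once the $\sigma_i$ and $u_i$ have been made bounded, $\sigma_ig_iu_i$ is supported on $Bg_iH$. So the equation splits according to double cosets, and by induction we may assume that there is only one, $BgH$. Changing variables and replacing $H$ by $gHg^{-1}$, we may assume that each $g_i$ lies in $B$.

The equation now splits according to the right cosets of $H\cap B$ in $H$. Hence a matrix over $\D(H\cap B)$ which defines the relations over $\U(H\cap B)$ also defines those over $\U(H)$. We may therefore assume that $H\leq B$.

If $B$ is trivial we are done. Otherwise choose a surjection $\theta:B\to\Z$, which is necessarily non-zero on some inner letter. Put $H_0=H\cap B_0$, and let $h\in H$ generate $H/H_0$. Consider \textit{polynomial} vectors
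$$u=\sum_{d=0}^kh^du_d,\qquad u_d\in\U(H_0)^m,$$
where $k=0$ if $H=H_0$. Write $\tau_i=p^{-1}q_i$ with $p,q_i\in\D(B_0)[t^{\pm1}]$. The element $p$ is invertible both in $\U(B)$ and in $\U(B_0)((t))$. So for polynomial $u$, the equation $\sum\tau_iu_i=0$ can be checked one degree at a time.

In a given degree, a term $\tau_i$ whose inner letters are killed by $\theta$ contributes at most one term, of the same weight. By Lemma \ref{weight}, each other $\tau_i$ contributes finitely many terms of smaller weight. So the inductive hypothesis applies in each degree, and the polynomial solutions form a rational submodule of $\U(H_0)^{m(k+1)}$. Thus they all lie in the submodule $\mathcal{R}'$ spanned by $\mathcal{R}\cap\D(H)^m$. This finishes the proof if $H=H_0$.

If $H\neq H_0$ we compare von Neumann dimensions. Multiplying on the left, make the coefficients of the row $q=(q_i)$ bounded. Let $T$ be the conditional expectation of the matrix $q^*q$ onto $\N(H)$. Its entries are Laurent polynomials in $h$ over $\N(H_0)$. Since $\|qu\|_2^2=(Tu,u)$ for $u\in\ell^2(H)^m$, we have $\ker T=\mathcal{R}\cap\ell^2(H)^m$.

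The orthogonal projection of $\ker T$ to $\bigoplus_{d=0}^kh^d\ell^2(H_0)^m$ has closure of $H_0$-dimension at least $(k+1)\dim_H\mathcal{R}$. The operator $T$ maps this closure into a bounded number of degrees, those near $0$ and near $k$. So the polynomial solutions have $H_0$-dimension at least $(k+1)\dim_H\mathcal{R}-C$. As they lie in $\mathcal{R}'$, their dimension is at most $(k+1)\dim_H\mathcal{R}'$. Letting $k\to\infty$ gives $\mathcal{R}=\mathcal{R}'$.
\end{proof}

\section{Crossings of pseudo-Anosov iterates}

Fix a map $M\to B\Gamma$ as at the start of Section 2. By the Nielsen--Thurston classification, we may assume that $\varphi$ preserves a system of disjoint \textit{cutting curves} which divide $\Sigma$ into \textit{pieces}, with the following property. A power $\psi=\varphi^m$ preserves each piece, and on each piece it is isotopic to the identity, a pseudo-Anosov map, or a linear map of a torus. We treat the pieces separately, so we replace $\psi$ by this model on each piece and lift the isotopy to $\widehat\Sigma$. Put $\Gamma_n=\eps^{-1}(mn)$.

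In this section $S$ is an injective pseudo-Anosov piece. A \textit{plane} over $S$ is a component $x$ of the preimage in $\widehat\Sigma$ of the interior of $S$. It is simply connected, and its stabilizer $H_x\leq G$ is isomorphic to $\pi_1(S)$. A circle which is non-trivial in $G$ is $\D$-acyclic. So the intersection form on $H_1(S;\D)$ is non-singular, and $\dim H_1(S;\D)=-\chi(S)>0$.

Give the interior of $S$ a singular flat metric of area one in which $\psi$ stretches horizontally by $\lambda>1$ and contracts vertically by $\lambda^{-1}$. Boundary components become punctures, which we count as singular points. A \textit{segment} is a compact arc of a leaf which contains no singular point. We use the following standard facts \cite{FLP}.
\begin{enumerate}
\item[(F1)] Segments minimize length in their homotopy classes. In a plane, a vertical and a horizontal segment meet at most once, and the horizontal segments joining two vertical segments fill a flat rectangle, possibly degenerate or empty. The horizontal leaves of a plane form an $\mathbb{R}$-tree, into which vertical segments embed isometrically.
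\item[(F2)] No leaf is closed or joins two singular points. Every sufficiently long segment meets a given non-empty open subset of $S$. The same holds in finite covers of $S$.
\item[(F3)] Let $I$ be a vertical and $J$ a horizontal segment in planes over $S$. The number of $\gamma\in\Gamma_n$ such that $\gamma J$ meets $I$ is $(|I||J|+o(1))\lambda^n$ as $n\to\infty$. For fixed $J$ it is at most $C(1+\lambda^n|I|)$, for all $I$ and all $n\in\Z$.
\item[(F4)] Flat rectangles in a plane have bounded area.
\end{enumerate}
The first half of (F3) follows from unique ergodicity, and the second reduces to $n=0$ by applying an element of $\Gamma_{-n}$. For (F4), apply a power of $\psi$ to make the rectangle nearly square, and note that every point is within bounded distance of a singular point.

Every statement in this section has a symmetric version, in which $\psi$ is replaced by $\psi^{-1}$ and the horizontal and vertical directions are exchanged.

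\begin{lem}\label{escape}
Let $B\leq H_x$ be finitely generated and of infinite index, and let $Z\subseteq x$ be compact. Then horizontal segments with both endpoints in $BZ$ have bounded length.
\end{lem}

\begin{proof}
Choose a compact polygonal subsurface $Z'\subseteq x/B$ which contains the image of $Z$ and whose complement is a union of annuli. Let $\ell$ be the length of $\partial Z'$. An excursion of a horizontal segment out of $Z'$ and back is an embedded arc in one of the annuli. It is homotopic to a subarc of $\partial Z'$, so its length is at most $\ell$.

Our segments therefore stay within horizontal distance $\ell$ of $Z'$. The set of points within this horizontal distance has finite area $a$. By subgroup separability \cite{Sco}, $B$ lies in a subgroup of finite index greater than $a$. In the corresponding cover of $S$, the closure of the image of this set has area at most $a$, so it misses an open set. Now apply (F2).
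\end{proof}

The groups $H_x\cap G_j$ are usually infinitely generated, and leaves may return to their orbits forever. The next lemma shows that such returns are sparse.

\begin{lem}\label{sparse}
The following holds for all large $j$. Given a vertical segment $e\subseteq x$, every segment of length at most $2\lambda^k$ in a non-singular horizontal leaf meets at most $C\lambda^k(1+k)^{-2}$ of the translates $he$ with $h\in H_x\cap G_j$. Here $C$ is independent of $k\geq0$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the stabilizer of $x$ in $\bigcup_n\Gamma_n$, and put $H'=H_x\cap G_j$. This is a normal subgroup of $\Lambda$. Choose a Markov partition for $\psi$ with sides on singular leaves \cite{FLP}, and lift its open rectangles to rectangles $R_a\subseteq x$. Put
$$\mathcal{P}_k(a,b)=\{\gamma\in\Lambda\cap\Gamma_k:\ R_a\cap\gamma R_b\neq\emptyset\}.$$
Regard the elements of $\mathcal{P}_1(a,b)$ as the edges from $a$ to $b$ of a finite directed graph. This graph is primitive, with growth rate $\lambda$. The intersections $R_a\cap\gamma R_b$ are connected. So, by the Markov property, multiplication identifies the paths of length $k$ from $a$ to $b$ with $\mathcal{P}_k(a,b)$.

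Up to the sides of rectangles, a neighborhood of $e$ is covered by finitely many $gR_a$ with $g\in H_x$. Likewise, a neighborhood of the given horizontal segment is covered by boundedly many $\beta R_b$ with $\beta\in\Lambda\cap\Gamma_k$. If $he$ meets the segment, then one of the elements $g^{-1}h^{-1}\beta$ lies in $\mathcal{P}_k(a,b)$. So it suffices to show that each coset of $H'$ contains at most $C\lambda^kk^{-2}$ paths of length $k\geq1$.

Two distinct loops $w,w'$ of equal length at a vertex generate a free semigroup. The group $\langle w,w'\rangle\cap H_x$ is generated by the conjugates of $h_1=w'w^{-1}$ by powers of $w$. If it were abelian it would be cyclic, and $\langle w,w'\rangle$ would be virtually abelian. So for some $i\geq1$, the element $h_2=w^ih_1w^{-i}$ does not commute with $h_1$. The loops
$$w_0=w^{i+1},\qquad w_1=w'w^i=h_1w_0,\qquad w_2=w^iw'=h_2w_0$$
have a common length $s$.

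Take $j$ so large that $h_1$ and $h_2$ do not commute modulo $H'$. They then generate a non-abelian torsion-free nilpotent subgroup of $\Lambda/H'$, which has growth of degree at least four. Finitely supported functions on such a group satisfy the Nash inequality \cite[Chapter VI]{VSC}
$$\|u\|_2^3\leq C\,\|u\|_1\big(\|u-uh_1\|_2^2+\|u-uh_2\|_2^2\big).$$
Summing over cosets with H\"older's inequality extends it to functions on $\Lambda/H'$. Put $\mu=(1+h_1+h_2)/3$. For a probability measure $u$ we get
$$\|u\mu\|_2^2\leq\|u\|_2^2-C^{-1}\|u\|_2^3 .$$
Translations preserve norms, so iteration gives $\|g_0\mu g_1\cdots\mu g_r\|_2^2\leq Cr^{-2}$ for all $g_i\in\Lambda/H'$. Splitting the product into two halves and using the Cauchy--Schwarz inequality, we find that
\begin{equation}\label{anti}
\text{every coefficient of }g_0\mu g_1\cdots\mu g_r\text{ is at most }Cr^{-2}.
\end{equation}

Cut each path of length $k$ into blocks of length $s$ and a remainder. Call a block \textit{free} if it is $w_0$, $w_1$ or $w_2$. By the large deviation estimate for finite Markov chains, there is $\delta>0$ such that all but $C\lambda^ke^{-\delta k}$ paths have at least $\delta k$ free blocks. Sort these paths into classes by fixing the positions of the free blocks and everything outside them. On each class, the product is distributed as $g_0\mu g_1\cdots\mu g_r$ with $r\geq\delta k$. The lemma follows from \eqref{anti}.
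\end{proof}

From now on, fix $j$ so that Lemma \ref{sparse} and its symmetric version hold for every injective pseudo-Anosov piece. As $G_j$ is normal, the choice of plane does not matter. Note that $H_x\cap G_j$ has infinite index in $H_x$.

Choose finite graphs $\Theta,\Theta'\subseteq S$, each carrying $\pi_1(S)$, whose edges are horizontal or vertical segments. We arrange that the leaves through their vertices are non-singular. We also arrange that the leaves through vertices of $\Theta$ lie in different $\psi$-orbits from those through vertices of $\Theta'$. Then $\Theta$ and $\psi^n\Theta'$ meet only at crossings in the interiors of edges. We write $e$ for edges of the preimage $\widehat\Theta$, and $e'$ for edges of $\widehat\Theta'$. All edges are oriented.

\begin{lem}\label{moment}
Let $e_1,e_2\subseteq x$ be vertical edges and let $e'$ be a horizontal edge. Let $r_n(h)$ be the number of $\gamma\in\Gamma_n$ such that $\gamma e'$ crosses both $e_1$ and $he_2$. Then for $n\geq0$,
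$$\sum_{h\in H_x\cap G_j}r_n(h)^2\leq C\lambda^{2n}.$$
\end{lem}

\begin{proof}
If $r_n(h)>0$, define the \textit{scale} of $h$ to be the least $k\geq0$ such that the rectangle between $e_1$ and $he_2$ has width at most $\lambda^k$. Then $k\leq n+C$. By (F4) the rectangle has height at most $C\lambda^{-k}$, so $r_n(h)\leq C\lambda^{n-k}$ by (F3).

At most $C\lambda^n$ segments $\gamma e'$ cross $e_1$. By Lemma \ref{sparse}, each of them crosses at most $C\lambda^k(1+k)^{-2}$ translates $he_2$ with $h\in H_x\cap G_j$ of scale $k$. So the elements of scale $k$ contribute at most
$$C\lambda^{n-k}\cdot\lambda^n\cdot\lambda^k(1+k)^{-2}$$
to the sum. Now sum over $k$.
\end{proof}

For edges $e_1,e_2$ in the same plane, put
$$q(e_1,e_2)=\int(e_1\cdot\ell)(e_2\cdot\ell)\,d\ell,$$
where $\ell$ runs over the horizontal leaves of that plane, with the transverse measure. The integrand does not depend on the orientation of $\ell$. Put $q(e_1,e_2)=0$ for edges in different planes. Define $q'(e_1',e_2')$ in the same way using vertical leaves.

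\begin{lem}\label{product}
If $e_1,e_2$ lie in the same plane, then for all $e_1',e_2'$,
$$\lim_{n\to\infty}\lambda^{-n}\sum_{\gamma\in\Gamma_n}(e_1\cdot\gamma e_1')(e_2\cdot\gamma e_2')=q(e_1,e_2)\,q'(e_1',e_2').$$
\end{lem}

\begin{proof}
By (F3), a pair $e,e'$ has boundedly many crossings for $n\geq0$ unless $e$ is vertical and $e'$ is horizontal. So both sides vanish unless the $e_i$ are vertical and the $e_i'$ are horizontal edges of a common plane.

Let $I\subseteq e_1$ be the overlap of $e_1$ and $e_2$ in the tree of horizontal leaves. Let $J\subseteq e_1'$ be the overlap of $e_1'$ and $e_2'$ in the tree of vertical leaves. Then $q=\pm|I|$ and $q'=\pm|J|$.

Suppose that $\gamma$ contributes to the sum, and let $p=e_1\cap\gamma e_1'$. The leaves containing $\gamma e_1'$ and $\gamma e_2'$ are at distance $O(\lambda^{-n})$ in the tree. So for large $n$, the point $p$ lies within $C\lambda^{-n}$ of $I$. Symmetrically, $\gamma^{-1}p$ lies within $C\lambda^{-n}$ of $J$.

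Conversely, suppose that $\gamma J$ crosses $I$ at a point $p$, and that $p$ and $\gamma^{-1}p$ are farther than $C\lambda^{-n}$ from the endpoints of $I$ and $J$ respectively. Then the rectangle between $\gamma e_1'$ and $\gamma e_2'$ passes completely across the rectangle between $e_1$ and $e_2$. So $\gamma$ contributes the sign of $qq'$. The result follows from (F3).
\end{proof}

A chain has \textit{level $j$} if it is a finite sum $f=\sum_{e\in E}f_e\,e$ with $f_e\in\U(G_j)$. We choose the edges of $E$ in distinct $G_j$-orbits, and so that any two of them lie either in the same plane or in planes in distinct $G_j$-orbits. We regard $f$ as a row vector and put $\|f\|_p=\max\|f_e\|_p$. Consider the matrix $Q$ with entries
$$Q_{e_1e_2}=\sum_{g\in G_j}q(e_1,ge_2)\,g,\qquad e_1,e_2\in E .$$
It is block diagonal, with one block $Q_x$ for each plane $x$ containing an edge of $E$. By Lemmas \ref{moment} and \ref{product} and Fatou's lemma, the entries of $Q_x$ lie in $\ell^2(H_x\cap G_j)$. Hence the \textit{energy}
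$$\E(f)=\tr(fQf^*)$$
is defined for bounded $f$, and it is continuous in $\|\cdot\|_4$.

If $f$ is finitely supported, then $\E(f)=\int|f\cdot\ell|^2\,d\ell$, where $\ell$ runs over the horizontal leaves of all planes over $S$. By Kaplansky's density theorem, every bounded chain is a $\|\cdot\|_4$-limit of uniformly bounded, finitely supported chains. So $\E\geq0$, and $Q$ is a positive operator. We define $\E'$ on chains in $\widehat\Theta'$ symmetrically.

\begin{prop}\label{positive}
Let $f$ be a cycle of level $j$ with coefficients in $\D(G_j)$. Let $b\in\N(G_j)$ be invertible in $\U(G_j)$, with $bf$ bounded. If $\E(bf)=0$, then $f$ is zero in $H_1(S;\D)$.
\end{prop}

\begin{proof}
The hypothesis says that $fQ^{1/2}=0$. The part of $f$ in each block is itself a cycle, so we may assume that $E$ lies in one plane $x$. Put $H'=H_x\cap G_j$.

Choose a basis $\{a_l\}$ of the right $\D(H')$-span of the coefficients of $f$. Then $f=\sum a_lz_l$, where the chains $z_l$ have coefficients in $\D(H')$. By independence each $z_l$ is a cycle. By Proposition \ref{disjoint}, $z_lQ^{1/2}=0$. It suffices to show that each $z_l$ is null-homologous.

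The coefficients of $z_l$ lie in $\D(B)$ for some finitely generated $B\leq H'$. Multiplying on the left, we replace $z_l$ by a cycle $z$ with coefficients in $\N(B)$ and with $\E(z)=0$. This is a square-summable cycle in $x$, supported on $BZ$, where $Z$ is the union of the edges of $E$. By Lemma \ref{escape}, a non-singular horizontal leaf meets only finitely many edges of $BZ$. Approximating $z$ by finitely supported chains on $BZ$ and using Fatou's lemma, we find that $z\cdot\ell=0$ for almost every $\ell$.

Since $x$ is simply connected, there is a locally constant function $u$ on $x-BZ$ which jumps by $z(e)$ across each edge $e$. By Lemma \ref{escape}, $u$ is eventually constant along any horizontal ray which misses the singular points. Call this constant the \textit{end value} of the ray. Nearby parallel rays have the same end value: apply Lemma \ref{escape} after adding to $Z$ a neighborhood of the starting point.

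The two end values of almost every leaf agree, because $z\cdot\ell=0$. By (F2), at least one of the two rays from any non-singular point misses the singular points. So the common end value is almost everywhere constant near each non-singular point. The non-singular points of $x$ form a connected set, so all rays have the same end value. We normalize it to be zero.

Let $v$ be a vertex of $\widehat\Theta'$ in $x$. If one of the horizontal rays from $v$ misses $BZ$, then $u(v)=0$. Otherwise, by Lemma \ref{escape}, the leaf through $v$ meets $BZ$ only within a fixed distance of $v$. In both cases $|u(v)|\leq\sum|z(e)|$, summed over the edges crossed by a horizontal segment of fixed length centered at $v$. There are finitely many $H_x$-orbits of vertices, so $u$ is square-summable on the vertices of $\widehat\Theta'$ in $x$.

Summation by parts now shows that $z\cdot z'=0$ for every square-summable cycle $z'$ on $\widehat\Theta'$. Since the intersection form is non-singular, $z$ is null-homologous.
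\end{proof}

\section{Pairing of hyperbolic pieces}

In this section we assume that $M\to B\Gamma$ is Lagrangian, that every cutting curve is non-trivial in $G$, and that every piece on which $\psi$ is not the identity is injective. Planes are taken over all the pseudo-Anosov pieces. We call distinct planes $x$ and $y$ \textit{twins} if $H_x=H_y$.

\begin{lem}\label{annulus}
For distinct planes $x$ and $y$, the group $H_x\cap H_y$ is either all of $H_x$, or finitely generated and of infinite index in $H_x$. Each plane has at most one twin.
\end{lem}

\begin{proof}
Put $B=H_x\cap H_y$. Abelian subgroups of $H_x$ are cyclic, so we may assume that $B$ is non-abelian. Give the piece below $x$ a hyperbolic metric with geodesic boundary, so that $x\subseteq\mathbb{H}^2$.

Non-commuting elements $a,b\in B$ freely generate a free group. Let $T$ be its Cayley tree. Let $z$ be the unit flow in $T$ from $a^r$ to $b^r$, continued beyond both ends by dividing equally among the three outgoing edges at each vertex. This is a square-summable cycle. Equivariant maps from $T$ to $x$ and to $y$ give cycles $z_x$ and $z_y$. The two maps are equivariantly homotopic in $EG$, so
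$$z_x-z_y\in\U(G)\otimes_{\D}L .$$
The map $T\to\mathbb{H}^2$ is a quasi-isometric embedding. So as $r\to\infty$, the two branching parts of $z_x$ converge to the attracting fixed points $a^+$ and $b^+$. Hence two such cycles in $x$ whose pairs of endpoints are linked have intersection number $\pm1$ for large $r$.

Let $X$ be the interior of the convex hull of the limit set of $B$. Suppose that $X$ meets $hX$ for some $h\in H_x-B$. The limit set is perfect, and attracting fixed points are dense in it. So we can choose flows $z,z'$ as above such that the endpoints of $z_x$ and $hz_x'$ are linked. The planes $x$, $y$ and $hy$ are distinct, so
$$(z_x-z_y)\cdot h(z'_x-z'_y)=z_x\cdot hz'_x=\pm1 .$$
This contradicts the isotropy of $L$. Therefore $X/B$ embeds in the piece. It has finite area, so $B$ is finitely generated. If $B$ has finite index, then $X$ is invariant under $H_x$, and so $B=H_x$.

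Finally, suppose that $y$ and $y'$ are distinct twins of $x$. Then flows with linked endpoints give $(z_x-z_y)\cdot(z'_x-z'_{y'})=\pm1$, again a contradiction.
\end{proof}

Let $M_\hyp$ be the mapping torus of $\varphi$ on the interiors of the pseudo-Anosov pieces. By Thurston's hyperbolization theorem, it is a hyperbolic manifold of finite volume, possibly disconnected or empty. We call it the \textit{hyperbolic part} of $M$.

\begin{thm}\label{pairing}
Every plane has a twin. Consequently, $M_\hyp$ is the orientation double cover of a $3$-manifold $\overline M$, and the restriction of $\eps$ to $M_\hyp$ is pulled back from $H^1(\overline M;\Z)$.
\end{thm}

\begin{proof}
The cutting curves are $\D$-acyclic. So $H_1(\Sigma;\D)$ is the orthogonal sum of the spaces $H_1(S;\D)$ over all pieces $S$. Injective tori contribute zero, and we ignore them.

We first split off the pieces whose planes have twins. Their union $\Sigma_0$ is $\varphi$-invariant. Since planes are contractible, there is a $G$-equivariant map sending each plane over $\Sigma_0$ to its twin, and it is unique up to equivariant homotopy. It induces an involution $\iota$ of $H_1(\Sigma_0;\D)$, and $z-\iota z\in L$ for all $z$.

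For square-summable cycles $z,z'$ in a single plane, isotropy gives $z\cdot z'+\iota z\cdot\iota z'=0$. It follows that
\begin{equation}\label{reverse}
\langle\iota z,\iota z'\rangle=-\langle z,z'\rangle
\end{equation}
on $H_1(\Sigma_0;\D)$. Both eigenspaces of $\iota$ are therefore isotropic, so each is its own annihilator. The $(-1)$-eigenspace $L_0$ lies in $L$. Hence $L=L_0\oplus L_1$, where $L_1$ is its own annihilator in the homology of the remaining pieces.

Suppose that some remaining piece is pseudo-Anosov. Let $\lambda$ be the largest stretch factor of $\psi$ on such a piece, and call the remaining pieces with this stretch factor \textit{top pieces}. Fix a top piece $S_0$. Some class in $L_1$ has non-zero component in $H_1(S_0;\D)$. Otherwise $H_1(S_0;\D)$ would lie in $L_1$ and be isotropic.

Choose graphs $\Theta$ and $\Theta'$ in all the remaining pieces: as in Section 4 on pseudo-Anosov pieces, and transverse to each other where $\psi$ is the identity. Represent our class by a cycle on $\Theta$ and by a cycle on $\Theta'$. Since $\D$ is the Ore field of $\D(G_j)*(G/G_j)$, clearing denominators gives cycles of level $j$ with coefficients in $\D(G_j)$. Multiplying once more, we obtain bounded cycles $f$ and $f'$ of level $j$ whose classes lie in $\U(G)\otimes_{\D}L_1$. By Proposition \ref{positive} and its symmetric version, their energies on $S_0$ satisfy
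\begin{equation}\label{pos}
\E_{S_0}(f)>0,\qquad\E'_{S_0}(f')>0 .
\end{equation}

For edges $e,e'$, put
$$A_n(e,e')=\sum_{\gamma\in\Gamma_n}(e\cdot\gamma e')\,\gamma\in\Z\Gamma .$$
Since $L$ is $\Gamma$-invariant and isotropic, for any $\gamma\in\Gamma_n$ we have
$$\sum_{e,e'}f_e\,A_n(e,e')\,(f'_{e'})^*=\langle f,\gamma f'\rangle\,\gamma=0 .$$
On a piece where $\psi$ is the identity, $\|A_n(e,e')\|_2$ is bounded. On a pseudo-Anosov piece with stretch factor $\lambda_S$, it is $O(\lambda_S^{n/2})$ by (F1) and (F3). Let $c_n(f,f')$ be the part of the sum coming from the top pieces. As $f$ and $f'$ are bounded, we conclude that
\begin{equation}\label{small}
\|c_n(f,f')\|_2^2=o(\lambda^n).
\end{equation}

We claim, on the other hand, that all bounded chains $f,f'$ of level $j$ satisfy
\begin{equation}\label{limit}
\lim_{n\to\infty}\lambda^{-n}\|c_n(f,f')\|_2^2=\sum_{S\text{ top}}\E_S(f)\,\E'_S(f').
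\end{equation}
Suppose first that $f$ and $f'$ are finitely supported, over the top pieces. Then $\|c_n(f,f')\|_2^2=\sum_{\gamma\in\Gamma_n}|f\cdot\gamma f'|^2$. This is a finite linear combination of the sums
$$\sum_{\gamma\in\Gamma_n}(e_1\cdot\gamma e_1')(e_2\cdot\gamma e_2').$$
By Lemma \ref{product}, the sums in which $e_1$ and $e_2$ lie in a common plane give the right side of \eqref{limit}.

Suppose instead that $e_1\subseteq x_1$ and $e_2\subseteq x_2$, with $x_1\neq x_2$. We show that the sum is bounded. By (F3) we may assume that the $e_i$ are vertical and the $e_i'$ horizontal. A contributing $\gamma$ takes the plane of $e_i'$ to $x_i$ for $i=1,2$. So all contributing elements lie in one coset $B\gamma_0$, where $B=H_{x_1}\cap H_{x_2}$. The planes $x_1$ and $x_2$ are not twins. By Lemma \ref{annulus}, after renumbering, $B$ is finitely generated and of infinite index in $H_{x_1}$. By Lemma \ref{escape}, the segment $\gamma_0e_1'$ meets a bounded number of $B$-translates of $e_1$, independently of $n$ and $\gamma_0$. This proves \eqref{limit} for finitely supported chains.

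For the general case, write $A_n=A_n(e,e')$ for edges over a top piece. By Lemma \ref{moment} and (F3), the part of $A_nA_n^*$ supported on $G_j$ has $\ell^2$-norm at most $C\lambda^n$. So for $a\in\N(G_j)$,
$$\|aA_n\|_2^2=\tr(a^*a\,A_nA_n^*)\leq C\lambda^n\|a\|_4^2 .$$
Together with the symmetric estimate, this gives
$$\lambda^{-n/2}\|c_n(f,f')\|_2\leq C\min\big(\|f\|_4\|f'\|_\infty,\ \|f\|_\infty\|f'\|_4\big),$$
where $C$ depends only on the two finite sets of edges. Now approximate $f$ and $f'$ in $\|\cdot\|_4$ by uniformly bounded, finitely supported chains. The quantities $\lambda^{-n/2}\|c_n\|_2$ converge uniformly in $n$, and the energies converge. This proves \eqref{limit}.

Energies are non-negative, so \eqref{pos}, \eqref{small} and \eqref{limit} are contradictory. Hence every plane has a twin.

It remains to construct $\overline M$. The stabilizer $\Lambda_x$ of $x$ in $\Gamma$ is the fundamental group of a component of $M_\hyp$. If $y$ is the twin of $x$, then $\Lambda_x=\Lambda_y$ by uniqueness of twins. The stabilizer $\Pi$ of the pair $\{x,y\}$ is torsion-free, and it contains $\Lambda_x$ with index one or two. By Mostow--Prasad rigidity, $\Pi$ is the fundamental group of a hyperbolic $3$-manifold which is covered by the components of $M_\hyp$ corresponding to $x$ and $y$.

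Let $\overline M$ be the disjoint union of these manifolds, one for each $\Gamma$-orbit of pairs of twins. Then $M_\hyp\to\overline M$ is a double cover. The class $\eps$ is pulled back from $\overline M$, because $\Pi\leq\Gamma$. The deck involution preserves $\eps$, so it induces homeomorphisms between fibers, up to isotopy. By \eqref{reverse} these reverse orientation. Hence so does the deck involution.
\end{proof}

\section{Concordance of fibered knots and their satellites}

\begin{proof}[Proof of the Main Theorem]
Apply Section 2 to a disk bounded by $K=K_1\#\cdots\#K_n$. The closed fiber of $K$ is a sphere with $n$ holes, on which the monodromy is the identity, with the fibers of the $K_i$ attached. Let $F_i\subseteq\Sigma$ be the union of the $c$ copies of the fiber of $K_i$.

We check that $H_1(F_i;\Q)$ has no non-zero invariant isotropic subspace. In case a, we have $c=1$, and this is the hypothesis. In case b, the characteristic polynomial of $\varphi$ on $H_1(F_i;\Q)$ is $\Delta_{K_i}(t^c)$, which is square-free. The $c$th powers of the roots of any of its irreducible factors include all the roots of $\Delta_{K_i}$. So each irreducible factor has a root on the unit circle, and is therefore symmetric. Thus $\Delta_{K_i}(t^c)$ has no non-constant factor $f(t)f(t^{-1})$, as required.

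By Proposition \ref{inj}, the components of the $F_i$ are injective. We take their boundaries as cutting curves, and Theorem \ref{pairing} applies. Here $M_\hyp$ is the disjoint union of the complements of the $K_i$. So we obtain an involution $i\mapsto i'$ of the indices, and orientation-reversing homeomorphisms between the complements of $K_i$ and $K_{i'}$ which preserve $\eps$. By \cite{GL} these extend over $\mathbb{S}^3$. They preserve the orientation of the meridian, so they reverse that of the knot. Thus $K_{i'}=-K_i$.

It remains to exclude $i'=i$. In case b, the Levine--Tristram signature of $K_i$ jumps at a simple root of $\Delta_{K_i}$ on the unit circle, so $K_i\neq-K_i$.

In case a, suppose that $i'=i$. Then the group of $K_i$ has index two in a torsion-free group $\Pi$, and its surjection $\eps$ onto $\Z$ extends to $\Pi$. The kernel of $\eps$ in $\Pi$ is torsion-free and contains the free group $\pi_1(F_i)$ with index two. It is therefore free, with Euler characteristic $\chi(F_i)/2$. This is impossible, as $\chi(F_i)$ is odd.
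\end{proof}

For an arbitrary fibered knot, we first compress the fiber.

\begin{thm}\label{general}
Let $K$ be a $\Q$-slice fibered knot. Then its closed monodromy extends over a compression body, possibly trivial, such that the hyperbolic part of the mapping torus of the inner boundary has a free orientation-reversing involution.

In particular, if $M_K$ is hyperbolic and has no such involution, then the closed monodromy extends over a non-trivial compression body.
\end{thm}

\begin{proof}
Attach $2$-handles to $\Sigma\times[0,1]$ along the curves given by Lemma \ref{loop}, and cap off the resulting spheres. This gives a union $Y$ of compression bodies whose fundamental groups inject into $G$. The map $\varphi$ preserves the kernels of the surjections from the surface groups onto these groups, so it extends over $Y$ \cite{Bon,CG83}.

The map $M_K\to B\Gamma$ extends over the mapping torus of $Y$. It restricts to the mapping torus $M'$ of the inner boundary $\Sigma'$, and the components of $\Sigma'$ are injective.

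Let $L'$ be the kernel of $H_1(\Sigma';\D)\to H_1(G;\D)$. Cycles on $\Sigma'$ can be pushed off the handles and into $\Sigma$, without changing their intersections or their classes in $H_1(G;\D)$. So $L'$ is isotropic. It has at least half the dimension, since $\Sigma'$ bounds a $3$-manifold over $BG$. Thus $M'\to B\Gamma$ is Lagrangian, and Theorem \ref{pairing} applies with essential cutting curves. Finally, $M'$ is also the mapping torus of the monodromy $\varphi^c$ on the inner boundary of one component of $Y$.
\end{proof}

We now return to satellites and surgery curves.

\begin{cor}\label{sat}
Let $K$ and $J$ be hyperbolic fibered knots whose Alexander polynomials are irreducible and have roots on the unit circle. (The latter condition holds if their signatures are non-zero.) Let $P$ be a pattern of winding number $w\neq0$. If $P(K)$ and $P(J)$ are smoothly concordant, then $K$ and $J$ are isotopic.
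\end{cor}

\begin{proof}
The knots $K$ and $J$ are $\Z[\frac1w]$-concordant, by \cite{Ray} for $(2,p)$--cables and by \cite{CDR} in general. Apply part b of the Main Theorem to $K\#-J$.
\end{proof}

Kawauchi \cite{Kaw} constructed $\Z[\frac12]$-slice disks from free orientation-reversing involutions of zero surgeries. For the following knots there is no other way to be $\Q$-slice.

\begin{cor}
Let $J$ be a fibered knot with $M_J$ hyperbolic. Suppose that $\Delta_J(t)$ is irreducible and is not a polynomial in $t^k$ for any $k>1$. Then the following are equivalent:
\begin{enumerate}
\item[a.] $J$ is topologically $\Q$-slice;
\item[b.] $M_J$ has a free orientation-reversing involution which acts trivially on $H_1(M_J)$;
\item[c.] $J$ is smoothly $\Z[\frac12]$-slice.
\end{enumerate}
In particular, b holds if $J$ is the surgery curve on a punctured Klein bottle with zero framing bounded by a smoothly slice knot.
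\end{cor}

\begin{proof}
Assume a, and apply Lemma \ref{loop} to a closed fiber $F\subseteq\Sigma$. The resulting curves span an isotropic subspace of $H_1(F;\Q)$ which is invariant under the monodromy. This subspace is zero by irreducibility, so the curves separate.

The image of $\pi_1(F)$ in $G$ is therefore a free product of $k$ closed surface groups. The monodromy permutes the corresponding summands of $H_1(F;\Q)$, and by irreducibility it does so transitively. So $\Delta_J$ is a polynomial in $t^k$. Hence $k=1$, and $F$ is injective. Theorem \ref{pairing} now gives b.

Assume b. Following \cite{Kaw}, let $V$ be the mapping cylinder of the quotient map of the involution. This is a smooth oriented $4$-manifold with boundary $M_J$. Its $\Z[\frac12]$-homology is the invariant part of that of $M_J$. So $V$ is a $\Z[\frac12]$-homology circle, with first homology generated by the meridian. Attaching a zero-framed $2$-handle along the meridian gives a $\Z[\frac12]$-homology ball with boundary $\mathbb{S}^3$, in which $J$ bounds the co-core. This proves c, which clearly implies a.

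The last statement follows from the main theorem of \cite{Ray}.
\end{proof}

\end{document}
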